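\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[parfill]{parskip}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{crl}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ci}{\mathcal{C}}
\newcommand{\Er}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{Delocalization at the band centre for\\ quantum percolation on the cubic lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
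\maketitle

\begin{abstract}
We prove that the adjacency operator of Bernoulli site percolation on $\Z^3$ is delocalized at the band centre $E=0$ when vacancies are sufficiently rare. A typical site then carries no square-summable zero mode, its zero-energy Green function is not square-summable, and exponential dynamical localization fails in every neighbourhood of zero. The zero modes also break the sublattice symmetry: an arbitrarily small imbalance in the dilution makes them cover almost all of one sublattice. All hopping amplitudes are equal to one, so the kernel cannot be read off from maximum matchings. The proof is a Peierls argument for the nullity itself, combined with the invariance of the chiral index.
\end{abstract}

\section*{Introduction}

Quantum percolation describes an electron hopping between the occupied sites of a randomly diluted lattice. It was introduced as a model of binary alloys \cite{dGLM,KE}, and its only parameter is the occupation probability $p$. On the cubic lattice the energy $E=0$ plays a special role. It is the fixed point of the chiral symmetry, and the density of states has an atom there, due to finitely supported zero modes.

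Whether the band centre is ever delocalized has been debated since the 1980s \cite{SAH}. Finite-size scaling led to the suggestion that the states at the centre are always localized \cite{SEG}, and later simulations found anomalous behaviour there \cite{SWF,Tr}. More recently, Bhola, Biswas, Islam and Damle \cite{BBID} computed maximum matchings of large samples. They predicted that in three dimensions weak dilution gives a delocalized phase at $E=0$, in which the sublattice symmetry is spontaneously broken. Matchings determine the kernel when the hopping amplitudes are generic. In the original model they only give a lower bound on its dimension, since equal amplitudes allow additional cancellations.

On the mathematical side, the density of states of percolation operators has been studied in \cite{CCFST,Ve,BSV}. On regular trees there is absolutely continuous spectrum for $p$ near one \cite{Bo} and none just above the classical threshold \cite{BO}. Coste and Salez \cite{CS} located the emergence of extended states at zero for sparse random graphs. The last three results rest on the resolvent recursion of a tree. On $\Z^d$ with $d\ge3$, a recent preprint \cite{OA} obtains an interval of absolutely continuous spectrum for the Anderson model with a weak, uniformly distributed potential. That model has neither vacancies nor chiral symmetry. We know of no published proof of delocalization at the band centre for quantum percolation on $\Z^d$.

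We give such a proof for the original model on $\Z^3$ and all $p$ close to one, see Theorems \ref{zero} and \ref{DD} and Corollary \ref{ssb}. The results concern the band centre, and we make no claim about the spectral type at nearby energies.

As in the theory of the quantum Hall effect \cite{BES,GKS}, the obstruction to localization is an index. Removing a site changes the sublattice imbalance by one. In a localized system this change has to be absorbed by exact zero modes near the site, and we show that there are too few of them. The underlying mechanism is that of Imry and Ma \cite{IM}: a region of size $L$ that supports zero modes needs an imbalance of order $L^2$, while the vacancies supply only $L^{3/2}$. To make this rigorous we adapt the Peierls argument of Ding and Zhuang for the random field Ising model \cite{DZ}, with the coarse-graining of \cite{Ch,FFS}.

The main difficulty is that the nullity has no evident surface tension. We derive one from two new estimates. Proposition \ref{dichotomy} shows that the support of every zero-energy solution is locally almost full or almost empty. Proposition \ref{rank} bounds the rank of random submatrices of a Green function. The closest precedent for the first estimate is the work of Ganguly and Nachmias \cite{GN} on Bernoulli potentials, which also exposes the disorder along diagonal lines and counts drops in dimension. Their solutions depend on a surface-order number of parameters, whereas here every vacancy on one sublattice adds a parameter.

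Section \ref{setting} contains the model and the statements. The two estimates are proved in Sections \ref{support section} and \ref{rank section}, and the Peierls argument is carried out in Section \ref{peierls section}. The main results are deduced in Section \ref{proof section}. The Appendix proves the known facts that we need, in the form in which we use them.

\section{Setting and main results}\label{setting}

{\bf Notation:} Distances are measured in the supremum norm, $C_L=[-L,L]^3\cap\Z^3$ and $e_1=(1,0,0)$. The even and odd sublattices of $\Z^3$ are $A$ and $B$, and $K$ is the adjacency operator of $\Z^3$. If $V$ is a space of functions, $V|_Z$ is the space of their restrictions to $Z$. Unless stated otherwise, $c$ and $C$ are positive absolute constants.

\subsection{Percolation setting}

In the configuration $\omega$, each site is independently occupied with probability $p$ and vacant with probability $q=1-p$. Let $\chi$ be the indicator function of the occupied sites. The Hamiltonian is
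\begin{equation*}
H=\chi K\chi\quad\text{on }\ell^2(\Z^3).
\end{equation*}
It anticommutes with $J=\one_A-\one_B$. We write $P_0$ for the projection onto $\ker H$.

Let $X$ and $Y$ be the sets of vacant sites in $A$ and in $B$. We call their elements \emph{pins} and \emph{sources}, respectively. A \emph{solution} is a function $\varphi:A\to\R$ such that
\begin{equation*}
\varphi=0\ \text{ on }X,\qquad K\varphi=0\ \text{ on }B\setminus Y.
\end{equation*}
It \emph{uses} the source $y$ if $(K\varphi)(y)\ne0$. Let $S$ be the union of the supports of all finitely supported solutions, and put
\begin{align*}
\theta_A&=\PP(0\in S\mid 0\text{ is occupied}),\\
\theta_B&=\PP(\text{some finitely supported solution uses }e_1\mid e_1\text{ is vacant}).
\end{align*}
Translation by $e_1$ exchanges the sublattices, so the same two numbers describe the zero modes living on $B$.

\subsection{Main results}

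Our first result concerns the fixed energy $E=0$.

\begin{thm}\label{zero}
As $q\downarrow0$ we have $\theta_A\to0$ and $\theta_B\to0$. With probability at least $1-q-\theta_A-\theta_B$,
\begin{equation}\label{SW}
P_0\delta_0=0\qquad\text{and}\qquad \lim_{\eta\downarrow0}\|(H-i\eta)^{-1}\delta_0\|=\infty .
\end{equation}
\end{thm}

On a finite cluster the two properties in \eqref{SW} exclude each other. When $q$ is small they hold together at most sites. We next turn to the dynamics.

\begin{dfn}\label{DL}
Let $\zeta\in(0,1]$. The operator $H$ is \emph{dynamically localized at $0$ with exponent $\zeta$} if there are an open interval $\mathcal I\ni0$ and constants $C_p,c_p>0$ such that
\begin{equation*}
\sup_{t\in\R}\ \E\,\big|\langle\delta_x,e^{itH}\one_{\mathcal I}(H)\delta_0\rangle\big|\le C_p\,e^{-c_p|x|^\zeta}\qquad\text{for all }x\in\Z^3 .
\end{equation*}
\end{dfn}

This condition follows from exponential decay of the averaged eigenfunction correlator near zero. Below the classical threshold it holds with $\zeta=1$ and $\mathcal I=\R$, because connection probabilities decay exponentially \cite{AB,Me}.

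\begin{thm}\label{DD}
There is $p_0<1$ such that, for every $p\in(p_0,1)$ and every $\zeta\in(\frac12,1]$, the operator $H$ is not dynamically localized at $0$ with exponent $\zeta$.
\end{thm}

The restriction $\zeta>\frac12$ comes from the logarithmic bound on the density of states in Lemma \ref{standard}.

To describe the symmetry breaking, let the sites of $A$ and $B$ be vacant with probabilities $a,b\in(0,1)$, and write $\theta_A(a,b)$ and $\theta_B(a,b)$ accordingly.

\begin{crl}\label{ssb}
For every $\eps>0$ and all sufficiently small $q$,
\begin{equation*}
\theta_A(a,q)\ge1-\eps\ \text{ for all }a<q,\qquad \theta_A(a,q)\le\eps\ \text{ for all }a\ge q .
\end{equation*}
For $a\le q$, the corresponding quantity $\theta_A(q,a)$ for the zero modes on $B$ is at most $\eps$.
\end{crl}

Thus the model with equal dilution lies on a line of first-order transitions.

\section{Supports of solutions}\label{support section}

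\subsection{The retarded Green function}

The vectors $u=(1,1,0)$, $v=(1,0,1)$, $v'=(1,0,-1)$ form a basis of $A$. We give the coordinates $(t,k,j)$ both to the site $tu+kv+jv'\in A$ and to the site $tu+kv+jv'-e_1\in B$. Then
\begin{align*}
(K\varphi)(t,k,j)={}&\varphi(t,k,j)+\varphi(t-1,k,j)+\varphi(t,k-1,j)\\
&+\varphi(t,k,j-1)+\varphi(t+1,k-1,j-1)+\varphi(t,k-1,j-1).
\end{align*}
The first of these six sites has the largest first Cartesian coordinate. Solving for it recursively gives a kernel $G$ on $A\times B$ such that $GK\varphi=\varphi$ for finitely supported $\varphi$. The entry of $G$ between $(t,k,j)\in A$ and $(t',k',j')\in B$ vanishes if $j<j'$. If $j=j'$, it vanishes unless $t\ge t'$ and $k\ge k'$, and then it equals
\begin{equation}\label{pascal}
(-1)^{t-t'+k-k'}\binom{t-t'+k-k'}{k-k'} .
\end{equation}
When working within one plane we remove the sign by multiplying all functions by $(-1)^{t+k}$. Then \eqref{pascal} is a polynomial in $t$ of degree $k-k'$.

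We call $t$ the \emph{time}, and a set with $(k,j)$ fixed a \emph{line}. By the symmetries of the lattice, each of the six vectors $\pm u,\pm v,\pm v'$ can play the role of $u$.

\subsection{Almost full or almost empty}

\begin{prop}\label{dichotomy}
For every $\eps>0$ there are $\rho>0$ and $\mu_0\ge1$ with the following property. Let $\Delta$ be a cube of side $M\ge\mu_0/q$, tiled by cubes of even side $r\le\rho/q$. Let $\Delta^+$ be its $C_0M$-neighbourhood, where $C_0$ is an absolute constant. There is an event, determined by the sites of $\Delta^+$ and of probability $1-o(1)$ as $q\to0$, on which every solution $\varphi$ satisfies:
\begin{enumerate}
\item there is a union $F$ of $r$-cubes such that $|(F\,\triangle\,\supp\varphi)\cap A\cap\Delta|\le\eps M^3$;
\item $\varphi$ uses at most $3q\,|\supp\varphi\cap\Delta^+|+\eps qM^3$ sources in $\Delta$.
\end{enumerate}
\end{prop}

The idea is that a source adds a randomly shifted polynomial to the solution, which destroys the zeros downstream. A solution with many zeros therefore cannot use the sources, and without them it is unlikely to vanish at the pins. The following lemma handles the freedom in the incoming data.

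Fix integers $Q,R,W\ge1$, an interval $I\subset\Z$ and a space $V$ of functions on $I$. Call $Z\subset I$ \emph{poor} if $|Z|\ge|I|/Q$ and $\dim V|_Z<R$. Let $\mathcal P(V,I)$ be the span of the polynomials of degree less than $W$ that agree with some element of $V$ on some poor set.

\begin{lemma}\label{poly}
If $|I|>2QW\,2^{2QR}$, then $\dim\mathcal P(V,I)<2QR$.
\end{lemma}

\begin{proof}
Suppose there are $2QR$ linearly independent such polynomials, with poor sets $Z_i$. Since $\sum_i|Z_i|\ge2R|I|$, at least $|I|/(2Q)$ points lie in $R$ or more of the sets. Hence some $R$ of the sets share more than $W$ points. On these points $V$ has dimension less than $R$. A nontrivial combination of the corresponding $R$ polynomials therefore has more than $W$ zeros, which is impossible.
\end{proof}

\begin{proof}[Proof of Proposition \ref{dichotomy}]
\emph{Step 1: cells and panels.} Let $\gamma$ be a small absolute multiple of $\min(\eps,1)$. Fix an integer $i_0\ge100/\gamma$, and put $\mathcal Q=\{2^i:i_0<i\le2i_0\}$ and $Q_1=4^{i_0}$. Choose integers $n,\nu$ with $n,\sqrt\nu\ge\gamma^{-1}\log Q_1$, and put $s=2n^2\nu$ and $m=nsQ_1$. Choose $R$ so large that, with $w=2Q_1R+s$ and $W=nw$,
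\begin{equation}\label{R}
mW\,2^{-R}(eQ_1)^s\le1 .
\end{equation}
None of these numbers depends on $q$. Finally let $L=L(q)$ be a multiple of $m$ with $qwL\to\nu$.

Divide each plane $j=\text{const}$ into \emph{cells} of $w$ lines and $L$ times, and group the cells into \emph{panels} of $n\times n$ cells. Divide the time range of a panel into $m$ equal \emph{slots}. A \emph{segment} is one slot on one line, so a panel has $mW$ segments. Order the panels by $j$, then by $k$, then by $t$. A source then has no influence, through $G$, on earlier panels.

Let $\Pi\subset\Delta^+$ be a parallelepiped made of panels that contains the $M$-neighbourhood of $\Delta$. Its number $N$ of cells satisfies $cqM^3\le\nu N\le CqM^3$. We choose $\mu_0$ so that $M^2\log Q_1\le\gamma\nu N$.

Let $x_{\mathsf c}$ and $y_{\mathsf c}$ be the numbers of pins and sources in the cell $\mathsf c$. By the law of large numbers, with probability $1-o(1)$,
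\begin{equation*}
\xi:=\sum_{\mathsf c}\big(|x_{\mathsf c}-\nu|+|y_{\mathsf c}-\nu|\big)\le3\sqrt\nu\,N .
\end{equation*}
We condition on counts with this property. A panel is \emph{crowded} if it has more than $s$ sources. The crowded panels contain at most $2\xi$ sources in total.

Fix $Q\in\mathcal Q$. Given a solution $\varphi$, let $z_{\mathsf c}$ be the fraction of the $A$-sites of $\mathsf c$ at which it vanishes. Let $\bar z_{\mathsf c}$ be $z_{\mathsf c}$ rounded up to a positive multiple of $Q^{-2}$. A cell is \emph{dense} if $\bar z_{\mathsf c}>5/Q$. It is \emph{blocked} if its translate by $2w$ lines and $L$ times is a dense cell of the same panel. Let $T(\varphi)$ be the number of sources in blocked cells used by $\varphi$, and put
\begin{equation*}
a_{\mathsf c}=\log(\bar z_{\mathsf c}+1/Q)+\one\{\mathsf c\text{ is not blocked}\}\log Q .
\end{equation*}
In Steps 2--4 we show that, with probability $1-o(1)$, every solution satisfies
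\begin{equation}\label{claim}
T(\varphi)\le\nu\sum_{\mathsf c}a_{\mathsf c}+C\gamma\nu N .
\end{equation}
Only the equations at sites of $\Pi$ will be used, so the event is determined by those sites.

\emph{Step 2: an exploration.} Let $\partial$ be the set of sites of $B$ within distance $2$ of both $\Pi$ and its complement, so that $|\partial|\le CM^2$. For every solution there is a function $\varrho$ supported on $\partial$ such that
\begin{equation}\label{rep}
\one_\Pi\varphi=G\varrho+\sum_{y\in Y\cap\Pi}(K\varphi)(y)\,G\delta_y .
\end{equation}

A \emph{script} consists of a value $\bar z_{\mathsf c}$ for each cell, and of one instruction for each uncrowded panel: \emph{plain}, \emph{resonant} or \emph{cut}. A cut also specifies a segment $I$ of the panel and an $R$-tuple of sites of $I$. The \emph{weight} of a script is the product of $(Q/(2|I|))^R$ over its cuts.

A script defines the following exploration. Start from $V=G\R^\partial$ and visit the panels in order. In each panel:
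\begin{itemize}
\item add to $V$ the functions $G\delta_y$ for its sources $y$, omitting those in blocked cells if the instruction is plain;
\item if the instruction is a cut, pass to the subspace vanishing at its $R$ sites;
\item reveal the pins one at a time, cell by cell and in random order within each cell, and pass each time to the subspace vanishing at the new pin.
\end{itemize}

Consider an uncrowded panel, and let $V$ be the space on entering it. For a segment $I$ on line $k$ and a source $y$ of the panel on a line $k_y\le k$, let $p_y$ be the polynomial \eqref{pascal}. We say that the panel \emph{resonates} if, for some $I$ and some $y$ with $k-k_y\ge w$, the polynomial $p_y$ lies in the span of $\mathcal P(V|_I,I)$ and the other $p_{y'}$.

By Lemma \ref{poly} this span has dimension less than $w$, whereas the translates of $p_y$ span a space of dimension greater than $w$. Hence some linear functional annihilates the span and, evaluated on $p_y$, is a nonzero polynomial of degree less than $W$ in the time of $y$. Given its line and the other sources, that time is uniform on at least $L-s$ values. So the conditional probability that the panel resonates, given the earlier panels, is at most $\pi:=msW^2/(L-s)=o(1)$.

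We say that the script \emph{succeeds} if the following three conditions hold.
\begin{itemize}
\item Every panel marked resonant resonates.
\item Every cut lowers the dimension by $R$.
\item Whenever a pin of a cell $\mathsf c$ is about to be revealed, $V$ vanishes identically at no more than a fraction $\bar z_{\mathsf c}$ of the sites of $\mathsf c$.
\end{itemize}
Let $d_1$ and $d_2$ be the numbers of resonant instructions and of cuts.

\emph{Step 3: every solution is detected.} We claim that, for every solution $\varphi$, the successful scripts that carry its values $\bar z_{\mathsf c}$ and satisfy
\begin{equation}\label{T}
T(\varphi)\le s(d_1+d_2)+2\xi
\end{equation}
have total weight at least one.

We build such scripts panel by panel, keeping in $V$ the right-hand side of \eqref{rep} with the sum restricted to the panels visited so far. This function equals $\varphi$ on those panels. It therefore survives the pins, and it guarantees the third condition for success.

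Consider a dense cell of an uncrowded panel. It has $z_{\mathsf c}>4/Q$, and at most $s$ of its $sQ_1$ slots contain a source of the panel. So it contains a segment, in a slot without sources, on which $\varphi$ vanishes at a fraction at least $3/Q$ of the sites. Choose one such segment in each dense cell. There are two cases.

Suppose first that, in one of these segments $I$, the zero set of $\varphi$ contains no poor set. Choose $R$ zeros in $I$ successively, so that their evaluation functionals are linearly independent on $V$. At each step the forbidden zeros form a set on which $V$ has dimension less than $R$, so there are fewer than $|I|/Q$ of them. This leaves at least $2|I|/Q$ choices. The resulting cuts have total weight at least one.

Otherwise, each chosen segment contains a poor set of zeros. If the panel resonates, mark it resonant. If it does not, consider a blocked cell and the segment $I$ in the dense cell that blocks it. On $I$, the function $\varphi$ is an element of $V$ plus the polynomial $\sum_y(K\varphi)(y)p_y$. The sum runs over the sources of the panel that precede the slot and are not above $I$. This polynomial belongs to $\mathcal P(V|_I,I)$. Every source of the blocked cell appears in the sum with $k-k_y\ge w$, so its coefficient is zero. We may therefore mark the panel plain.

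Used sources in blocked cells occur only in panels that are not plain. This gives \eqref{T} and proves the claim.

\emph{Step 4: counting.} Let $f$ be the number of pins that lower the dimension. For a successful script, the final space satisfies
\begin{equation}\label{dimcount}
0\le\dim V\le|\partial|+\nu\,\#\{\text{unblocked cells}\}+3\xi+s(d_1+d_2)-Rd_2-f .
\end{equation}
While the third condition for success holds, a pin of $\mathsf c$ fails to lower the dimension with conditional probability at most $\bar z_{\mathsf c}$. Hence, for a fixed script,
\begin{equation*}
\E\big[Q^{-f};\ \text{success}\big]\le\pi^{d_1}\prod_{\mathsf c}(\bar z_{\mathsf c}+1/Q)^{x_{\mathsf c}}\le\pi^{d_1}Q^{\xi}\prod_{\mathsf c}(\bar z_{\mathsf c}+1/Q)^{\nu}.
\end{equation*}
Together with \eqref{dimcount}, this gives
\begin{equation*}
\PP(\text{success})\le\pi^{d_1}\,Q^{|\partial|+4\xi+s(d_1+d_2)-Rd_2}\,e^{\nu\sum a_{\mathsf c}} .
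\end{equation*}
Now sum over scripts with their weights. By Step 3 and \eqref{R},
\begin{equation*}
\E\sup_\varphi e^{T(\varphi)-\nu\sum a_{\mathsf c}}\le Q^{2N+|\partial|+6\xi}\big(1+\pi(eQ)^s+mW2^{-R}(eQ)^s\big)^N\le e^{C\gamma\nu N}.
\end{equation*}
Since $N\to\infty$, Markov's inequality proves \eqref{claim}, simultaneously for all $Q\in\mathcal Q$.

\emph{Step 5: conclusion.} In each panel at most $3n$ dense cells fail to block a cell. So the number of unblocked cells exceeds the number of non-dense cells by at most $3N/n$. A non-dense cell has $Qz_{\mathsf c}\le5$ and $\log(1+Q\bar z_{\mathsf c})\le Qz_{\mathsf c}+1/Q$. A dense cell has $\log(\bar z_{\mathsf c}+1/Q)\le-(1-z_{\mathsf c})+2/(Qz_{\mathsf c})$. Therefore
\begin{equation*}
\sum_{\mathsf c}a_{\mathsf c}\le4\gamma N+25\sum_{\mathsf c}\min\Big(Qz_{\mathsf c},\frac1{Qz_{\mathsf c}}\Big)-\sum_{\mathsf c\text{ dense}}(1-z_{\mathsf c}).
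\end{equation*}
For every $z$ we have $\sum_{Q\in\mathcal Q}\min(Qz,1/(Qz))\le4$. So for some $Q\in\mathcal Q$, depending on $\varphi$, the middle term is at most $\gamma N$. For this $Q$, inequality \eqref{claim} gives
\begin{equation*}
T(\varphi)\le C\gamma\nu N,\qquad\sum_{\mathsf c}z_{\mathsf c}(1-z_{\mathsf c})\le C\gamma N .
\end{equation*}
Each non-dense cell has at least half of its $A$-sites in $\supp\varphi$. The unblocked cells therefore contain at most $3q|\supp\varphi\cap\Pi|+C\gamma\nu N$ sources, and Part 2 follows.

The second bound shows that, for $|i|\le\gamma L$, at most $C\gamma M^3$ pairs $x,x+iu$ in $\Pi\cap A$ have exactly one member in $\supp\varphi$. We require the same for $v$ and $v'$. Take $\rho=\gamma\nu/(4w)$, so that $2r\le\gamma L$. Any two sites of $A$ in one $r$-cube are joined by three such steps. Hence at most $C\gamma r^3M^3$ pairs lying in a common $r$-cube have exactly one member in $\supp\varphi$. Part 1 follows by letting $F$ be the union of the $r$-cubes in which most sites of $A$ belong to $\supp\varphi$.
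\end{proof}

\section{Rank estimates}\label{rank section}

\subsection{Random submatrices of the Green function}

The next estimate says that a surplus of sources is transported along the lines and compensates a later surplus of pins. We write $G[X',Y']$ for the submatrix of $G$ with rows $X'$ and columns $Y'$.

\begin{prop}\label{rank}
Fix $\mu\ge1$. Let $\Gamma$ be a union of $n$ cubes of side $M$, where $1\le qM\le\mu$. Independently, let each $x\in\Gamma\cap A$ belong to $X'$ with probability $\alpha(x)\le2q$, and each site of $\Gamma\cap B$ belong to $Y'$ with probability $q$. Then
\begin{equation*}
\E\big(|X'|-\rank G[X',Y']\big)\le\sup_{T\subset A}\Big(\sum_{x\in T\cap\Gamma}(\alpha(x)-q)-\tfrac12|T\setminus(T+u)|\Big)+o(1)\,nM^2
\end{equation*}
as $q\to0$, uniformly in $\Gamma$ and $\alpha$.
\end{prop}

\begin{proof}
Divide each plane into strips of $W$ consecutive lines, with $W$ fixed. The matrix is block triangular with respect to the strips, so its rank is at least the sum of the ranks of the diagonal blocks. Consider one strip, with lines $1,\dots,W$. We call its pins (sites of $X'$) and its sources (sites of $Y'$) \emph{events}.

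Take all combinations of the functions $G\delta_y$, with $y$ a source of the strip, that vanish at the pins of the strip up to time $t$. Their values at time $t$ form a space $V_t\subset\R^W$. Between events we have $V_t=\mathsf UV_{t-1}$, where $\mathsf U=(1-\mathsf N)^{-1}$ and $\mathsf N$ is the nilpotent shift $\delta_k\mapsto\delta_{k+1}$. A source on line $k$ adds the vector $\mathsf U\delta_k$.

A pin is \emph{wasted} if its constraint follows from the previous ones. The number of pins minus the rank of the block is the number of wasted pins. For $0\le i\le W$ put
\begin{equation*}
g_i(t)=\dim V_t|_{[1,i]}-\#\{\text{pins wasted up to time }t\}.
\end{equation*}
These numbers change only at events. A pin lowers each of them by at most one, and a source lowers none. Call an event on line $k$ \emph{regular} if no other event occurs at the same time and
\begin{itemize}
\item for a pin: $g_i$ is unchanged for every $i<k$ with $g_i<g_k$;
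\item for a source: $g_i$ increases for every $i\ge k$ with $g_i<g_{k-1}+(i-k+1)$.
\end{itemize}

Most events are regular. Let $V$ be the space just after an event. If $g_i<g_k$, some $\phi\in V$ has its first nonzero entry in $(i,k]$. Then $(\mathsf U^s\phi)(k)$ is a nonzero polynomial in $s$, and away from its zeros a pin arriving $s$ steps later leaves $g_i$ unchanged. If $g_i<g_{k-1}+(i-k+1)$, some functional on $\R^{[1,i]}$ annihilates $V$ but not all of $\delta_k,\dots,\delta_i$. Its value on $\mathsf U^{1-s}\delta_k$ is a nonzero polynomial in $s$, and away from its zeros a source increases $g_i$.

Thus each event is followed by at most $2W^3$ exceptional times, which are known in advance. An event occurs at a given time with probability at most $3qW$. The expected number of irregular events in all strips is therefore at most $CW^4q^2nM^3=o(1)nM^2$.

For $f:\Z\to\{0,\dots,W\}$, let $\Var^+f$ be the sum of its upward jumps. An event at $(t',k)$ is \emph{below} $f$ if $k\le f(t')$. We claim that for all $t$ and $i$ there is an $f$, equal to $i$ after time $t$, such that
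\begin{equation}\label{path}
g_i(t)\ge\#\{\text{sources below }f\}-\#\{\text{pins below }f\}+\Var^+f-\#\{\text{irregular events}\},
\end{equation}
where only events up to time $t$ are counted. This follows by induction on $t$, starting from $f\equiv i$. The path for $(t-1,i)$ also works for $(t,i)$, with two exceptions. At a regular pin on a line $k>i$ with $g_i=g_k$, take the path for $(t-1,k)$ and lower it to $i$ after time $t$. At a regular source on a line $k\le i$ with $g_i=g_{k-1}+(i-k+1)$, take the path for $(t-1,k-1)$ and raise it to $i$ after time $t$.

With $i=0$ and $t$ large, \eqref{path} bounds the number of wasted pins. It remains to replace the counts by their means, uniformly in $f$. Cut time into intervals of length $\lfloor\beta/q\rfloor$, where $\beta\le1/12$. On each interval, replace $f$ by its maximum when counting pins and by its minimum when counting sources. By Doob's inequality, passing to the means then causes an error whose expected supremum is at most $C\sqrt{\beta W}$. Returning to $f$ costs at most $3\beta$ times its oscillation on the interval. The oscillations add up to at most $2\Var^+f+W$, so this cost is at most $\frac12\Var^+f+3\beta W$.

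The set $T=\{(t,k):k\le f(t)\}\subset A$ satisfies $|T\setminus(T+u)|=\Var^+f$. At most $CnM^2/W$ strips meet $\Gamma$, and they do so in at most $CnM^3q/(\beta W)$ intervals. The shift by $e_1$ between the coordinates on $A$ and on $B$ changes the means by at most $CqnM^2$. The total error is thus $CnM^2(\beta+\mu/\sqrt{\beta W}+o(1))$. Let $q\to0$, then $W\to\infty$, then $\beta\to0$.
\end{proof}

\subsection{A layer without pins}

Dual solutions, which live on $B$, hardly penetrate a thick layer that contains no pins.

\begin{lemma}\label{layer}
Let $d$ be a multiple of $4$. Consider the functions $\psi:B\to\R$ with $K\psi=0$ on $A\cap C_d$ and $\psi=0$ on $Y\cap C_d$. Their restrictions to $C_{d/2}$ form a space of expected dimension at most $Cd^2e^{-qd/4}$.
\end{lemma}

\begin{proof}
Impose the condition $\psi=0$ only on $Y\cap(C_d\setminus C_t)$, and let $R_t$ be the dimension of the resulting restrictions to $C_t$. If $\psi$ vanishes on the shell $C_t\setminus C_{t-2}$, then $K(\one_{C_t}\psi)=0$ everywhere. Since $K$ is injective on finitely supported functions, $\psi$ then vanishes on $C_t$. Hence $R_d\le Cd^2$, and the shell contains $R_t$ sites with linearly independent evaluation functionals. Each of them belongs to $Y$ with probability $q$, so $\E R_{t-2}\le(1-q)\E R_t$.
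\end{proof}

\section{A Peierls argument for the nullity}\label{peierls section}

Fix a large integer $\kappa$, and take $\rho,\mu_0$ from Proposition \ref{dichotomy} with $\eps=\kappa^{-4}$. Let $r=2\lfloor\rho/(2q)\rfloor$, let $\ell$ be a fixed multiple of $r$ such that $q\ell\ge\mu_0$ for small $q$, and put $M=\kappa\ell$. Let $d$ be the least multiple of $4$ exceeding $12q^{-1}\log\kappa$. For large $\kappa$ we have $5d<M$. Tile $\Z^3$ by \emph{blocks} of side $M$. A block is \emph{good} if the event of Proposition \ref{dichotomy} holds for it.

\begin{prop}\label{peierls}
For every sufficiently large $\kappa$, the probability that the block of the origin contains more than $\ell^3$ sites of $S$ tends to zero as $q\to0$.
\end{prop}

The proof occupies this section. Let $\Lambda$ be a large cube made of blocks, and let $Z(\omega)$ be the dimension of the space of solutions supported in $\Lambda$. Within this section $S$ denotes the union of their supports, which is the support of a generic such solution. It suffices to prove the statement for this set, uniformly in $\Lambda$.

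Let $U$ be a finite union of blocks and $\omega'$ an independent copy of $\omega$. Define
\begin{equation*}
\omega^U(x)=\begin{cases}\omega(x)&x\notin U,\\ \omega(x-e_1)&x\in U,\ x-e_1\in U,\\ \omega'(x)&x\in U,\ x-e_1\notin U.\end{cases}
\end{equation*}
This configuration has the law of $\omega$, and it exchanges pins and sources inside $U$. Put
\begin{equation*}
\ch(U)=|Y\cap U|-|X\cap U|,\qquad\Phi(U)=Z(\omega^U)-Z(\omega)+\ch(U).
\end{equation*}
We show that a contour made of $n$ blocks forces $\Phi(U)\ge c\kappa^{-2}nM^2$ for the region $U$ it encloses. Lemma \ref{chaining} shows that this is unlikely.

\subsection{Contours}

A block is \emph{empty} if at most $\ell^3$ of its sites lie in $S$, and \emph{full} if at most $\ell^3$ of its $A$-sites lie outside $S$. It is \emph{regular} if it and its $26$ neighbours are all empty or all full. A set of blocks is \emph{connected} if it is so when blocks at block distance at most $10$ are joined. A \emph{contour} is a connected component $\Ci$ of the set of irregular blocks. We write $\Ci_i$ for the union of the blocks within block distance $i$ of $\Ci$.

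A pair $(\Ci,U)$ is \emph{admissible of size $n$} if $\Ci$ is a connected set of $n$ blocks within block distance $10n$ of the origin, $U$ is a finite union of blocks, and both blocks along each boundary face of $U$ belong to $\Ci$. There are at most $C^n$ such pairs.

\begin{lemma}\label{contour}
If the block of the origin is not empty, there is an admissible pair $(\Ci,U)$ such that $\Ci$ is a contour, $U\subset\Lambda$, and every block of $\Ci_{10}\setminus\Ci$ is full if it lies in $U$ and empty otherwise.
\end{lemma}

\begin{proof}
Let $\sigma$ be the indicator of the full blocks. It jumps only between irregular blocks, and all its jumps around an elementary square belong to one contour. So the part of its gradient carried by a contour $\Ci$ is the gradient of a finitely supported function $\sigma_\Ci$, and $\sigma=\sum_\Ci\sigma_\Ci$. On $\Ci_{10}$, the difference $\sigma-\sigma_\Ci$ is a constant $c_\Ci\in\{0,1\}$. Hence $\sigma_\Ci$ takes values in $\{-c_\Ci,1-c_\Ci\}$.

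If the block of the origin belongs to a contour with $c_\Ci=0$, choose that contour. Otherwise the block is either full, or lies in a contour with $\sigma_\Ci(0)=-1$. In both cases some contour has $\sigma_\Ci(0)=1$, hence $c_\Ci=0$, and we choose it. Put $U=\{\sigma_\Ci=1\}$. The blocks of $U$ along its boundary are full, so they lie in $\Lambda$, and therefore $U\subset\Lambda$.
\end{proof}

Goodness has a bounded range of dependence and probability $1-o(1)$. By a union bound, with probability $1-o(1)$ every admissible pair has the following property:
\begin{equation}\label{good}
\text{at least half of the blocks of $\Ci$ have only good blocks within block distance $2$.}
\end{equation}
Assume this, and take $(\Ci,U)$ from Lemma \ref{contour}, of size $n$. Let $\Gamma_0$ be the union of the good blocks in $\Ci_2$. Proposition \ref{dichotomy} gives a union $F\subset\Gamma_0$ of $r$-cubes with
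\begin{equation}\label{approx}
|(F\,\triangle\,S)\cap A\cap\Gamma_0|\le C\kappa^{-4}nM^3 .
\end{equation}
Put $F'=\Gamma_0\setminus F$.

\begin{lemma}\label{pairs}
There are $\hat u\in\{\pm u,\pm v,\pm v'\}$ and $1\le s\le2\ell$ such that
\begin{equation*}
\mathcal N:=\#\{x\in F\cap A:\ x+s\hat u\in F'\}\ge c\,n\ell^3 .
\end{equation*}
\end{lemma}

\begin{proof}
Take a block as in \eqref{good}. Since it is irregular, the cube formed by it and its neighbours contains at least $\ell^3-27\eps M^3\ge\ell^3/2$ sites of each of $F\cap A$ and $F'\cap A$. Slide a cube of side $\ell$ inside it. Either $F$ has density in $[\frac14,\frac34]$ in some position, or its density is always below $\frac14$, or always above $\frac34$. In each case there are at least $c\ell^6$ pairs in $(F\cap A)\times(F'\cap A)$ at distance at most $\ell$.

Join each pair by three steps along $u,v,v'$, with coefficients at most $2\ell$ in absolute value. These steps stay in $\Gamma_0$, and one of them goes from $F$ to $F'$. A given step serves at most $C\ell^2$ pairs. Summing over the blocks gives at least $cn\ell^4$ steps from $F$ to $F'$, and there are $12\ell$ choices of $(\hat u,s)$.
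\end{proof}

From now on $G$ is the Green function for which $\hat u$ plays the role of $u$.

We next choose surfaces along which to cut. For an integer $0\le o<M$ put
\begin{equation*}
\Gamma=\Ci_4+(o,o,o),\qquad\Omega=U\setminus\Gamma,\qquad D=\Omega\cup\Gamma .
\end{equation*}
Let $\Sigma_+$ be the set of sites within distance $2d$ of both $\Omega$ and $\Omega^c$. Let $\Sigma_-$ be the set of sites within distance $3$ of both $D$ and $D^c$. Since $\Ci_3\subset\Gamma\subset\Ci_5$, both sets lie in $\Ci_6\setminus\Ci_2$ and run along faces of the shifted grid. Moreover $\Sigma_+\subset U$ and $\Sigma_-\cap U=\emptyset$. So $\Sigma_+$ lies in full blocks and $\Sigma_-$ in empty ones. Averaging over $o$, we can choose it so that
\begin{equation}\label{offset}
|S\cap\Sigma_-|\le Cn\ell^3/M,\qquad|(A\cap\Sigma_+)\setminus S|\le Cn\ell^3d/M .
\end{equation}
We call $(\Ci,U,\Gamma_0,F,\hat u,s,o)$ the \emph{data} of the contour. The number of possible data of size $n$ is at most $M^2e^{C_\kappa n}$, with $C_\kappa$ independent of $q$.

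\subsection{Moving the pins}

Fix deterministic data of size $n$, and put $\Er=\kappa^{-3}(\log\kappa)\,nM^2$ and $\delta=1/(4\ell)$. Realize $\omega$ by independent uniform variables $\tau_x\in[0,1]$, a site being vacant if $\tau_x<q$. Define a new set of pins $X'=\{x\in A:\tau_x<\alpha(x)\}$, where
\begin{equation*}
\alpha=0\text{ on }\Sigma_+,\qquad\alpha=q-\delta\text{ on }F,\qquad\alpha=q+\delta\text{ on }F',\qquad\alpha=q\text{ elsewhere.}
\end{equation*}
Let $X^-=X\setminus X'$ and $X^+=X'\setminus X$. Thus pins are removed where the solutions are present, and added where they are absent.

Let $\partial\Omega$ be the set of sites of $\Omega$ within distance $2$ of $\Omega^c$. Let $\mathcal R$ be the dimension of the restrictions to $\partial\Omega$ of the functions $\psi:B\to\R$ with $K\psi=0$ on $A\cap\Sigma_+$ and $\psi=0$ on $Y\cap\Sigma_+$.

\begin{lemma}\label{three}
With probability $1-o(1)$, all data satisfy
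\begin{gather}
\rank G[X'\cap\Gamma,Y\cap\Gamma]\ge|X\cap X'\cap\Gamma|+\delta\mathcal N-\Er,\label{a}\\
\mathcal R\le C\Er,\qquad\ch(D)\le\ch(U)+\Er.\label{b}
\end{gather}
\end{lemma}

\begin{proof}
Let $T\subset A$. For each pair counted by $\mathcal N$, either $x\in T$, or $x+s\hat u\notin T$, or the line enters $T$ between the two sites. Hence
\begin{equation*}
\mathcal N\le|F\cap T|+|(F'\cap A)\setminus T|+2\ell\,|T\setminus(T+\hat u)| .
\end{equation*}
So the supremum in Proposition \ref{rank} is at most $\delta|F'\cap A|-\delta\mathcal N=\E|X^+|-\delta\mathcal N$. This gives \eqref{a} in expectation, with $o(1)nM^2$ in place of $\Er$.

Cover $\partial\Omega$ by $CnM^2/d^2$ translates of $C_{d/2}$ centred in $\partial\Omega$. Lemma \ref{layer} gives $\E\mathcal R\le C\kappa^{-3}nM^2$. Both $D$ and $U$ are unions of disjoint cubes of even side, so $\ch(D)-\ch(U)$ has mean zero.

Each of the three quantities has bounded differences in at most $CnM^3$ independent variables. A deviation of $\Er/2$ therefore has probability at most $e^{-c\kappa^{-6}nM}$. Since $M\to\infty$, the sum over all data and all $n$ tends to zero.
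\end{proof}

Let $Z'$ be the dimension of the space of solutions supported in $\Lambda$ when the set of pins is $X'\cup(\Sigma_-\cap A)$. The following upper bound is deterministic.

\begin{lemma}\label{upper}
If $U\subset\Lambda$, then
\begin{equation*}
Z'\le Z(\omega^U)+|Y\cap D|-|X'\cap\Omega|-\rank G[X'\cap\Gamma,Y\cap\Gamma]+\mathcal R .
\end{equation*}
\end{lemma}

\begin{proof}
A solution vanishing on $\Sigma_-$ splits into solutions supported in $D$ and in $D^c$. Write $Z'=Z_{\rm in}+Z_{\rm out}$ accordingly.

Let $\mathcal U$ be the space of functions supported in $(D\cap A)\setminus(X'\cup\Sigma_-)$ with $K\varphi=0$ on $B\setminus(Y\cup\Omega)$. The pins of $X'\cap\Omega$ lie far from $\Omega^c$, so dropping them would raise $\dim\mathcal U$ by exactly $|X'\cap\Omega|$. After they are dropped, $K$ embeds the space into the functions $\varrho$ on $(B\cap\Omega)\cup(Y\cap\Gamma)$ with $G\varrho=0$ on $X'\cap\Gamma$. Hence
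\begin{equation}\label{U}
\dim\mathcal U\le|B\cap\Omega|+|Y\cap\Gamma|-\rank G[X'\cap\Gamma,Y\cap\Gamma]-|X'\cap\Omega| .
\end{equation}
The solutions supported in $D$ lie in the kernel of $K:\mathcal U\to\R^{(B\cap\Omega)\setminus Y}$. If $\mathcal W$ is the orthogonal complement of the range of this map, then
\begin{equation}\label{index}
Z_{\rm in}\le\dim\mathcal U-|B\cap\Omega|+|Y\cap\Omega|+\dim\mathcal W .
\end{equation}

By duality, each element of $\mathcal W$ extends to a function $\psi$ on $B$ that vanishes on $Y$ and satisfies $K\psi=0$ on $(D\cap A)\setminus(X'\cup\Sigma_-)$. This set contains $A\cap\Sigma_+$. So the subspace $\mathcal W_0\subset\mathcal W$ of elements vanishing on $\partial\Omega$ has codimension at most $\mathcal R$.

An element of $\mathcal W_0$, extended by zero, vanishes on $Y$ and satisfies $K\psi=0$ on $A\setminus X$, because $X'\cap\Omega\subset X$. Its translate by $e_1$ is therefore a solution for $\omega^U$, supported in $\Omega\subset\Lambda$. The solutions counted by $Z_{\rm out}$ are also solutions for $\omega^U$, and they are supported outside $D$. Thus $Z_{\rm out}+\dim\mathcal W_0\le Z(\omega^U)$. Combining this with \eqref{U} and \eqref{index} proves the lemma.
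\end{proof}

\subsection{The cost of a contour}

\begin{proof}[Proof of Proposition \ref{peierls}]
Let $\mathfrak B$ be the event that the block of the origin is not empty and that \eqref{good} holds for all admissible pairs. On $\mathfrak B$, choose data as above, as a function of $\omega$. Given $\omega$, each occupied site of $F'\cap A$ lies in $X^+$ with probability at most $2\delta$. Put $E=S\cap(X^+\cup\Sigma_-)$. By \eqref{approx}, \eqref{offset} and Markov's inequality, with conditional probability at least $\frac12$,
\begin{equation}\label{sizes}
|X^+\cup\Sigma_-|\le C_1\kappa\,nM^2,\qquad|E|\le C_1\kappa^{-3}nM^2,
\end{equation}
where $C_1$ is an absolute constant. We show that, outside an event of probability $o(1)$, this implies
\begin{equation}\label{lower}
Z'\ge Z(\omega)+|X^-|-C\Er .
\end{equation}

Fix deterministic data, and condition on $Y$, $X'$ and $X^+$. For $E_0\subset X^+\cup\Sigma_-$, let $V^{E_0}$ be the space of solutions supported in $\Lambda$ with pins $A\cap(X'\cup\Sigma_-)\setminus E_0$. Reveal $X^-$ site by site, and impose each of its pins on the current space. Call a site \emph{dead} if the current space vanishes there when the site is examined.

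Each examined site $x$ lies in $X^-$ with conditional probability at most $2(q-\alpha(x))$. The exponential supermartingale inequality shows that, with probability at least $1-e^{-\lambda}$,
\begin{equation}\label{waste}
\#\{\text{dead sites of }X^-\}\le\lambda+4\sum_{x\in F\cup\Sigma_+,\ x\text{ dead}}(q-\alpha(x)).
\end{equation}
Under the first bound in \eqref{sizes}, at most $e^{C\Er}$ sets $E_0$ satisfy the second. Take for $\lambda$ a sufficiently large absolute multiple of $\Er$. Then, with probability $1-o(1)$, inequality \eqref{waste} holds for all data and all such $E_0$.

Now take the data of the contour and $E_0=E$. The original solutions vanish on $(X^+\cup\Sigma_-)\setminus E$, so the exploration ends with exactly the original solution space. In particular, no dead site lies in $S$. By \eqref{approx} and \eqref{offset}, the sum in \eqref{waste} is at most
\begin{equation*}
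C\delta\kappa^{-4}nM^3+Cqn\ell^3d/M\le C\Er .
\end{equation*}
Every pin of $X^-$ that is not dead lowers the dimension by one. So $\dim V^E\ge Z(\omega)+|X^-|-C\Er$. Since $Z'\ge\dim V^E-|E|$, this proves \eqref{lower}.

Finally, $|X^-|+|X'\cap\Omega|+|X\cap X'\cap\Gamma|=|X\cap D|$. Combining \eqref{lower} with Lemmas \ref{pairs}, \ref{three} and \ref{upper}, we obtain
\begin{equation*}
\Phi(U)\ge\delta\mathcal N-C\Er\ge\big(c\kappa^{-2}-C\kappa^{-3}\log\kappa\big)nM^2\ge\tfrac c2\,\kappa^{-2}nM^2
\end{equation*}
for large $\kappa$. Apply Lemma \ref{chaining} with $\lambda=\frac c2\kappa^{-2}M^{1/2}$, which tends to infinity as $q\to0$. It shows that the last inequality has probability $o(1)$. Hence $\frac12\PP(\mathfrak B)=o(1)$, uniformly in $\Lambda$.
\end{proof}

\section{Proofs of Theorems \ref{zero} \& \ref{DD} and of Corollary \ref{ssb}}\label{proof section}

We first record how the kernel responds to one vacancy. Let $H$ and $H'$ be the operators with the site $x$ occupied and vacant, respectively, and let $P_0,P_0'$ be their kernel projections. On the sublattice of $x$, the kernel gains $\delta_x$ and acquires the constraint $\varphi(x)=0$ on its old elements. On the other sublattice, the equation at $x$ is dropped. Thus
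\begin{equation}\label{response}
P_0'-P_0=|\delta_x\rangle\langle\delta_x|-\Pi_1+\Pi_2,
\end{equation}
where $\Pi_1$ and $\Pi_2$ are projections of rank at most one, on the sublattice of $x$ and on the other sublattice. We have $\Pi_1\ne0$ exactly when $P_0\delta_x\ne0$, and $\Pi_2\ne0$ exactly when $\delta_x\in\Ran H$. By Lemma \ref{standard}, both kernels are spanned by finitely supported functions, so
\begin{equation}\label{prob}
\PP(\Pi_1\ne0)=\theta_A,\qquad\PP(\Pi_2\ne0)=\theta_B .
\end{equation}

\begin{proof}[Proof of Theorem \ref{zero}]
The expected number of sites of $S$ in a block is $p\theta_AM^3/2$. Proposition \ref{peierls} gives $\limsup_{q\to0}\theta_A\le2\kappa^{-3}$, and $\kappa$ is arbitrary.

A generic finitely supported solution uses every source of a given block that can be used at all. Taking expectations in Part 2 of Proposition \ref{dichotomy} gives
\begin{equation*}
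\tfrac12q\theta_BM^3\le\big(C\theta_A+\eps+o(1)\big)qM^3 .
\end{equation*}
Hence $\theta_B\to0$. The limit in \eqref{SW} is finite only if $\delta_0\in\Ran H$, so the last assertion follows from \eqref{prob}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{DD}]
Choose $p_0$ so that $\theta_A+\theta_B\le\frac14$ for $p\in(p_0,1)$. Suppose that Definition \ref{DL} holds with $\zeta>\frac12$. In this proof constants may depend on $p$. If $g(E)=\int\hat g(t)e^{itE}dt$ is supported in $\mathcal I$, then
\begin{equation}\label{decay}
\E|g(H)(y,z)|\le C\|\hat g\|_1e^{-c|y-z|^\zeta}.
\end{equation}
The same bound holds after conditioning on the state of one site.

Fix a smooth even function $h:\R\to[0,1]$, supported in $(-1,1)$ and equal to one near zero, and put $h_\eta=h(\cdot/\eta)$. For large $L$ let $\eta=\exp(-c_1L^\zeta)$, with $c_1$ small. Let $f:\Z^3\to[0,1]$ be $1/L$-Lipschitz, equal to one on $C_{2L}$ and zero outside $C_{3L}$. Define
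\begin{equation*}
\Theta=\Tr\big[fJ\big(P_0-h_\eta(H)^2\big)\big],\qquad\Xi=\sum_{x\in C_L}J(x)\big(\one\{x\text{ is vacant}\}-q\big).
\end{equation*}
We derive incompatible bounds on $\E[\Theta\,\Xi]$.

\emph{Lower bound.} Let $x\in C_L$, and let $H,H'$ be as in \eqref{response}. Along $H_s=H+s(H'-H)$, anticommutation with $J$ gives
\begin{equation*}
\frac{d}{ds}\Tr J(H_s^{2m}-H^{2m})=\sum_{i=0}^{2m-1}(-1)^i\Tr\big[J(H'-H)H_s^{2m-1}\big]=0 .
\end{equation*}
Summing the power series of the cosine and integrating, we obtain the invariance of the chiral index:
\begin{equation*}
\Tr J\big(h_\eta(H')^2-h_\eta(H)^2\big)=0 .
\end{equation*}
So in $\Tr fJ(h_\eta(H')^2-h_\eta(H)^2)$ we may replace $f$ by $f-1$, which vanishes within distance $L$ of $x$.

Write the difference of squares as $h_\eta(H)\mathsf D+\mathsf D\,h_\eta(H')$, where
\begin{equation*}
\mathsf D=h_\eta(H')-h_\eta(H)=i\int\hat h_\eta(t)\int_0^te^{i(t-s)H}(H'-H)e^{isH'}\,ds\,dt .
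\end{equation*}
The perturbation $H'-H$ is supported within distance one of $x$, and $\int|t\hat h_\eta(t)|dt=C/\eta$. Applying \eqref{decay} to $h_\eta(H)e^{i(t-s)H}$ and to $e^{isH'}h_\eta(H')$ gives
\begin{equation*}
\E\big|\Tr fJ\big(h_\eta(H')^2-h_\eta(H)^2\big)\big|\le C\eta^{-1}e^{-cL^\zeta}\le\tfrac14
\end{equation*}
for small $c_1$ and large $L$. Together with \eqref{response} and \eqref{prob}, this shows that vacating $x$ increases $J(x)\Theta$ by at least $\frac12$ in expectation. Therefore
\begin{equation}\label{cov}
\E[\Theta\,\Xi]\ge\tfrac12pq\,|C_L| .
\end{equation}

\emph{Upper bound.} Put $\mathsf S=\operatorname{sgn}(H)h_\eta(H)$, with $\operatorname{sgn}0=0$. Then $h_\eta(H)^2-P_0=\mathsf S^2$, and $\mathsf S$ connects only opposite sublattices. Hence
\begin{equation*}
\Theta=-\tfrac12\sum_{y,z}\big(f(y)-f(z)\big)J(y)\,|\mathsf S(y,z)|^2,\qquad\E|\Theta|\le CL^2\sum_z|z|\,\E|\mathsf S(0,z)|^2 .
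\end{equation*}
Lemma \ref{standard} gives $\sum_z\E|\mathsf S(0,z)|^2\le CL^{-\zeta}$.

To control large $z$, write $\operatorname{sgn}\cdot h_\eta$ as the sum of $\operatorname{sgn}\cdot h_{2^{-m}\eta}$ and of $m$ dilates of the smooth function $\operatorname{sgn}\cdot(h-h_{1/2})$. By \eqref{decay} and Lemma \ref{standard},
\begin{equation*}
\E|\mathsf S(0,z)|\le Cme^{-c|z|^\zeta}+Cm^{-1/2}.
\end{equation*}
Optimizing in $m$ gives $\E|\mathsf S(0,z)|^2\le Ce^{-c|z|^\zeta}$, uniformly in $\eta$. Splitting the sum at $|z|=\log^2L$, we obtain $\E|\Theta|\le CL^{2-\zeta}\log^2L$.

Finally, $|\Theta|$ and $|\Xi|$ are at most $CL^3$, and $\PP(|\Xi|>L^{3/2}\log L)\le2e^{-c\log^2L}$. Thus
\begin{equation*}
\E[\Theta\,\Xi]\le CL^{7/2-\zeta}\log^3L .
\end{equation*}
Since $\zeta>\frac12$, this contradicts \eqref{cov} for large $L$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ssb}]
The solution space grows when pins are removed or sources are added. So $\theta_A(a,b)$ and $\theta_B(a,b)$ are nonincreasing in $a$ and nondecreasing in $b$, and the upper bounds follow from Theorem \ref{zero}.

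Let $z(a,b)$ be the expected dimension of the space of solutions supported in a cube $\Lambda$, divided by $|\Lambda\cap A|$. The following relations hold up to errors that vanish as $\Lambda\uparrow\Z^3$. The rank-nullity theorem and the symmetry between the sublattices give $z(a,b)-z(b,a)=b-a$. Differentiating site by site gives $-\partial_az\le\theta_A$ and $\partial_bz\le\theta_B$. For $a<q$ it follows that
\begin{equation*}
(q-a)\,\theta_A(a,q)\ge z(a,q)-z(q,q)=(q-a)+z(q,a)-z(q,q)\ge(q-a)\big(1-\theta_B(q,q)\big).
\end{equation*}
Theorem \ref{zero} now gives the lower bound.
\end{proof}

\appendix
\section*{Appendix}
\setcounter{subsection}{0}
\renewcommand{\thesubsection}{\Alph{subsection}}
\counterwithin{equation}{subsection}
\counterwithin{thm}{subsection}

\subsection{Uniform control of the fluctuations}

The following lemma adapts the argument of \cite{DZ,FFS} to our contours.

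\begin{lemma}\label{chaining}
The probability that $\Phi(U)\ge\lambda nM^{3/2}$ for some $n$ and some admissible pair of size $n$ tends to zero as $\lambda\to\infty$, uniformly in $q$, $\Lambda$ and even $M$.
\end{lemma}

\begin{proof}
We measure sets in blocks. The configurations $\omega^U$ and $\omega^{U'}$ have the same product law, and they coincide outside a fixed set of at most $2M^3|U\triangle U'|$ sites. Given their common values, $Z(\omega^U)$ and $Z(\omega^{U'})$ have the same mean. Changing one site changes $Z$ by at most one, and $\ch(U)-\ch(U')$ has mean zero. The bounded difference inequality gives
\begin{equation}\label{increments}
\PP\big(|\Phi(U)-\Phi(U')|\ge t\big)\le C\exp\Big(-\frac{ct^2}{M^3|U\triangle U'|}\Big).
\end{equation}

Let $U_j$ be the union of the dyadic cubes of side $2^j$ in which $U$ has a strict majority, so that $U_0=U$. The set $U$ has at most $6n$ boundary faces. The relative isoperimetric inequality in a box shows that $|U_j\triangle U_{j+1}|\le C2^jn$, and that $U_j$ has at most $C4^{-j}n$ boundary faces of side $2^j$. In particular, $U_j=\emptyset$ once $4^j>Cn$.

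Each boundary face of $U_j$ is a face of a dyadic cube containing a block of $\Ci$. List these blocks along a tour of $\Ci$, starting from the origin. The successive displacements have total length at most $Cn$. Since $U_j$ is determined by its boundary, there are at most $\exp(C(j+1)4^{-j}n)$ possible pairs $(U_j,U_{j+1})$.

Apply \eqref{increments} to all these pairs, with $t=\frac1{10}\lambda nM^{3/2}2^{-j/4}$. For large $\lambda$ and $4^j\le Cn$, the probability that some increment at level $j$ exceeds $t$ is at most
\begin{equation*}
C\exp(-c\lambda^2n2^{-3j/2})\le C\exp(-c\lambda^2n^{1/4}).
\end{equation*}
These thresholds add up to less than $\lambda nM^{3/2}$, and $\Phi(\emptyset)=0$. Summing over $j$ and $n$ completes the proof.
\end{proof}

\subsection{The spectrum near zero}

Both parts of the next lemma are known, see \cite{Ve} and \cite{Lu}.

\begin{lemma}\label{standard}
Almost surely, the finitely supported zero modes are dense in $\ker H$. Moreover, for $0<\eta<1$,
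\begin{equation*}
\E\,\langle\delta_0,\one_{\{0<|H|<\eta\}}\delta_0\rangle\le\frac{\log6}{\log(1/\eta)} .
\end{equation*}
\end{lemma}

\begin{proof}
Let $P$ project onto the orthogonal complement, in $\ker H$, of the finitely supported zero modes. If $\psi\in\Ran P$ vanishes on $C_L\setminus C_{L-2}$, then $\one_{C_L}\psi$ is a finitely supported zero mode. It is orthogonal to $\psi$, hence zero. Thus $\Tr(\one_{C_L}P)\le CL^2$, and stationarity gives $P=0$.

The restriction of $H$ to $C_L$ is a symmetric integer matrix of norm at most $6$. The product of its nonzero eigenvalues is a nonzero integer. If $k$ of them lie in $(-\eta,\eta)$, then $\eta^k6^{|C_L|}\ge1$. The bound follows from the weak convergence of the eigenvalue counting measures, applied to the open set $\{0<|E|<\eta\}$.
\end{proof}

\end{document}
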